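\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bk}[1]{\langle #1\rangle}

\title{The conjugacy problem in $\Out(F_n)$ is in NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n$ the conjugacy problems in $\Out(F_n)$ and $\Aut(F_n)$ belong to NP, when automorphisms are given by the images of a basis. No assumption is made on growth, irreducibility or unipotence.

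This follows from a quantitative theorem on suspensions. If two automorphisms of size at most $N$ are conjugate, then some fibre and orientation preserving isomorphism between their mapping tori sends generators to words of length at most $N^{C(n)}$, and so does its inverse.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Short conjugators}

Two conjugate mapping classes of a surface are conjugate by an element whose length is linear in theirs \cite{MM,Tao}. Such a bound says more than decidability. A conjugator can be guessed and then checked in polynomial time, so the conjugacy problem is in NP.

The conjugacy problem in $\Out(F_n)$ \cite[Question 27]{BV} has been attacked one class of automorphisms at a time. There are solutions for fully irreducible automorphisms \cite{Sel,Los}, for Dehn twists and their roots \cite{CL,KLV}, for atoroidal automorphisms \cite{Dah}, for unipotent automorphisms of polynomial growth \cite{FH19}, and in rank three \cite{DFMT}. Dahmani and Touikan reduced the general case to questions about polynomially growing suspensions \cite{DT21}, and answered these for unipotent linear growth \cite{DT23}. Bartlett answered them when the polynomial part has finite order \cite{Bar}. The general problem is recorded as open in \cite{AGHW}. Polynomial bounds are known for some neighbouring questions, such as the word problem \cite{Sch} and the detection of full irreducibility \cite{CMP,Kap}.

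In this paper we bound conjugators for all automorphisms at once.

\subsection{Mapping tori}

Fix a basis of $F_n$. The \emph{size} of $\alpha\in\Aut(F_n)$ is the largest length of the image of a basis element. The mapping torus
\[ \bbT_\alpha=\bk{F_n,t\mid t^{-1}at=\alpha(a),\ a\in F_n} \]
is generated by the basis and $t$. The \emph{height} $h:\bbT_\alpha\to\bbZ$ is the exponent sum of $t$, and an isomorphism of mapping tori is \emph{fibre and orientation preserving} if it preserves heights. Such an isomorphism $\bbT_\alpha\to\bbT_\beta$ exists exactly when $\alpha$ and $\beta$ are conjugate in $\Out(F_n)$. It can be chosen to send $t$ to $t$ exactly when they are conjugate in $\Aut(F_n)$; see \cite[Proposition 1.2]{DT23}.

The word metric of $\bbT_\beta$ is also a way of compressing elements of $F_n$. A word of length $L$ and height zero is a product of at most $L$ elements $\beta^k(a)^{\pm1}$, with $a$ in the basis and $|k|\le L$. We measure conjugators in this metric.

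\subsection{Objectives and results}

\begin{thm}[Polynomial isomorphisms]\label{thm:main}
For every $n\ge2$ there is a constant $C$ with the following property. Let $\alpha,\beta\in\Aut(F_n)$ have size at most $N$, where $N\ge2$, and be conjugate in $\Out(F_n)$. Then there is a fibre and orientation preserving isomorphism $\psi:\bbT_\alpha\to\bbT_\beta$ such that $\psi$ and $\psi^{-1}$ send generators to words of length at most $N^C$.

If $\alpha$ and $\beta$ are conjugate in $\Aut(F_n)$, one can also require $\psi(t)=t$.
\end{thm}

\begin{thm}\label{thm:NP}
For every $n$, the conjugacy problems in $\Out(F_n)$ and $\Aut(F_n)$ are in NP, automorphisms being given by the images of a basis. In particular they can be solved in polynomial space, and in time $2^{N^{O(1)}}$.
\end{thm}

\begin{proof}
The certificate consists of $\alpha^{-1}$ and $\beta^{-1}$, which have polynomial size (Lemma \ref{lem:inverse}), and of the words given by Theorem \ref{thm:main}. One checks that heights are preserved, that relators are sent to $1$, and that the two maps are inverse to each other. Each word to be tested has height zero, so it defines a straight-line program of polynomial size over $F_n$. Triviality of such a program is decidable in polynomial time \cite{Loh}, \cite[Theorem 3.5]{Sch}.
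\end{proof}

The proof uses none of the partial solutions listed above. We have not estimated $C$, and we do not obtain a deterministic polynomial time algorithm.

\subsection{Overview of the arguments and methods}

We regard $\bbT_\alpha$ and $\bbT_\beta$ as one group with two word metrics, and look for an automorphism that makes them polynomially equivalent.

We first build a graph $\Gamma$ on which the group acts, with vertex stabilizers that are trivial or virtually of the form $V\times\bbZ$, with $V$ free. Its edges, and a family of loops that normally generates its fundamental group, are small for both metrics. The construction is by induction on the rank of the fibre. Section \ref{sec:split} treats suspensions that split over a cyclic group, using a tree of cylinders \cite{GL11}. Section \ref{sec:unsplit} treats the others, using a train track and the point stabilizers of its limit tree, as in \cite{GJLL}. The main points there are that some translate of the train track is small for any given metric, and that paths stop cancelling after polynomially many iterations. The latter is proved by counting overlaps, as is done for self-similar tilings \cite{Sol}; compare the polynomial search for Nielsen paths in \cite{Kap}.

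The problem then becomes one about the vertex stabilizers. In Section \ref{sec:local} we bound the solutions of a Whitehead problem in virtually free groups, by collapsing a complex in a product of two trees. This technique comes from \cite{FP,Gui,Tou}. In Section \ref{sec:global} the local solutions are assembled by solving a linear system of bounded size.

Two earlier works are close to this plan. Dahmani and Touikan \cite{DT23} reduce the mixed Whitehead problem in unipotent linear suspensions to double cosets in groups $V\times\bbZ$ and linear equations on exponents. Our last section follows their scheme. Andrew, Guerch, Horbez and Wade \cite{AGHW} use a canonical splitting to reduce finiteness properties of centralizers to the case of finite order monodromy. The graph $\Gamma$ plays a similar role here, with the addition of metric control.

\section{Background on suspensions and their geometry}

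\subsection{Conventions}

Fix $n$ and $N$. A quantity is \emph{bounded} if it is bounded in terms of $n$. It is \emph{polynomial} if its absolute value is at most $N^C$ with $C$ bounded, and \emph{exponential} if it is at most $2^P$ with $P$ polynomial. Two points are \emph{close} if their distance is polynomial. An isometry $g$ is \emph{small at $x$} if $gx$ is close to $x$. When these words occur in a hypothesis, the exponent in the conclusion depends on the exponent in the hypothesis. All inductions that increase an exponent have bounded depth.

\begin{lem}\label{lem:inverse}
In rank at most $n$, an automorphism of polynomial size has an inverse of polynomial size. Hence a polynomially Lipschitz homotopy equivalence between graphs of rank at most $n$, with polynomially many edges, is covered by a quasi-isometry with polynomial constants.
\end{lem}

\begin{proof}
For outer automorphisms this is \cite{AKB}; see \cite[\S4]{LSV}. So there is $\alpha'$ of polynomial size with $\alpha'\alpha$ inner. An inner automorphism of polynomial size has a conjugator of polynomial length. For the second statement, collapse maximal trees.
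\end{proof}

\subsection{Lifts, markings and levels}

Fix a mapping torus $\bbT$ of an automorphism of $F_n$. There is a bounded $K$ such that the $K$-th power $\theta$ of any outer automorphism is forward rotationless \cite{FH11}. We use two consequences, from \cite[\S3]{FH11}. First, $\theta$-periodic conjugacy classes are fixed. Second, a representative of $\theta^k$ with non-abelian fixed subgroup is the $k$-th power of a representative of $\theta$ with the same fixed subgroup.

Put $m=K\cdot((6n)!)^n$. A \emph{lift} is an element of $\bbT$ of height $m$. By the first fact, a lift that normalizes a cyclic subgroup of $F_n$ centralizes it.

\begin{lem}\label{lem:roots}
Two lifts with a common non-trivial power are equal.
\end{lem}

\begin{proof}
Let $\Phi_1^k=\Phi_2^k$, and let $V$ be the centralizer of this element in $F_n$. By the two facts, it has a $k$-th root $\Phi_0$ that centralizes $V$. Then $\Phi_i=g_i\Phi_0$ with $g_i\in V$ and $g_i^k=1$.
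\end{proof}

A \emph{suspension} is a subgroup $G\le\bbT$ that contains a lift and whose \emph{fibre} $F=G\cap F_n$ has rank $r\le n$. A \emph{marking} of $G$ is a basis of $F$ together with an element $t$ of least positive height, such that conjugation by $t$ has polynomial size. It defines a left-invariant word metric. We write $\mu=m/h(t)$ and $G_0=G\cap h^{-1}(m\bbZ)$. We call $G$ \emph{ample} if $r\ge1$ and $((6n)!)^r$ divides $\mu$. The group $\bbT$ is ample. If $G$ is ample, so is any subgroup $H$ whose fibre is non-trivial of rank less than $r$ and which satisfies $[h(G):h(H)]\le 6n$.

For a lift $\Phi\in G$, let $Z(\Phi)$ be its centralizer in $G$ and put $V_\Phi=Z(\Phi)\cap F$. The rank of $V_\Phi$ is at most $r$ \cite{BH}, so $Z(\Phi)$ is a suspension.

In a marked suspension, the coset $Ft^k$ spans a Cayley tree $T_k$, the \emph{level} $k$. Distances in these trees are called \emph{horizontal}. The \emph{flow} $x\mapsto xt$ is polynomially bi-Lipschitz from $T_k$ to $T_{k+1}$. An element $g$ of height $jh(t)$ acts on each level by $\hat g(x)=gxt^{-j}$. It is \emph{horizontally small} at $x$ if $\hat g(x)$ is horizontally close to $x$. By bounded cancellation, the flow and the maps $\hat g$ with $j$ bounded preserve geodesics, medians and projections up to polynomial error. We say that they preserve them \emph{coarsely}.

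\begin{lem}\label{lem:subword}
Let $y,z$ lie in the same level and be close to $x$. Then the horizontal geodesic $[y,z]$ has exponential length, and all its vertices are close to $x$.
\end{lem}

\begin{proof}
Flow a short path from $y$ to $z$ into their level. This covers $[y,z]$ by polynomially many geodesics $[pt^j,qt^j]$, where $p,q$ are adjacent and close to $x$, and $j$ is polynomial. Each vertex of $[pt^{i\pm1},qt^{i\pm1}]$ is uniformly close to a vertex of $[pt^i,qt^i]$. Apply this $|j|$ times.
\end{proof}

\subsection{Subgroups}

For a non-trivial finitely generated $A\le F$, let $T_A$ be its minimal subtree in a given level. The \emph{core} of $A$ is $T_A/A$. Its \emph{natural edges} are the segments between consecutive branch points. A \emph{cyclic splitting} of a suspension is a non-trivial minimal action on a tree, without inversion, in which the fibre has trivial edge stabilizers.

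\begin{lem}[Long edges]\label{lem:long}
Let $G$ be marked, let $H\le G$ be a suspension with non-abelian fibre $A$, and let $M$ be polynomial. Either the core of $A$ has polynomial size, or $H$ has a cyclic splitting $R$ with the following property. For every $x\in G$, the elements of $H$ of height $0$ or $m$ that move $x$ horizontally by at most $M$ have a common fixed vertex in $R$.
\end{lem}

\begin{proof}
Translating by $H$, flowing a bounded amount and projecting, we need only consider $x\in T_A\subset T_0$, with a larger polynomial $M$. Let $B\ge M$ be a polynomial bound for the Lipschitz constants and coarse errors of the maps $\hat g$ with $|h(g)|\le m$. The core has at most $3n$ natural edges. So for some polynomial $D\ge B$, none has length between $D$ and $100B^2D$. Call the longer ones \emph{long}. If there are none, the core has polynomial size.

Otherwise let $R$ be obtained from $T_A$ by collapsing the other edges. Two branch points give the same vertex of $R$ exactly when they are joined by a chain of branch points with steps at most $D$, or equivalently with steps at most $100B^2D$. For $g\in H$ the map $\hat g$ coarsely preserves branch points and betweenness, so it induces an automorphism of $R$. This is an action of $H$, and we subdivide to remove inversions. If $x$ is within $10B^2$ of a collapsed component, the elements in question fix the corresponding vertex. If not, they preserve the long edge containing $x$.
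\end{proof}

A suspension $H\le G$ is \emph{based at $x$} if its fibre is non-trivial and generated by elements small at $x$, or if $H$ is cyclic and its generator is small at $x$.

\begin{lem}\label{lem:based}
If $H$ is based at $x$, it has a marking for which $g\mapsto gx$ is polynomially Lipschitz and has an $H$-equivariant, polynomially Lipschitz left inverse $G\to H$.
\end{lem}

\begin{proof}
If $H$ is cyclic, use the height. Otherwise let $A$ be its fibre, and assume $x\in T_0$. If $A$ is cyclic, regard one orbit of vertices of $T_A$ as branch points. A maximal tree in the core gives a basis of $A$. Projecting to $T_A$ and passing to a nearest branch point gives an equivariant Lipschitz map $\nu:T_0\to A$, which we normalize by $\nu(x)=1$. Choose $s\in H$ of least positive height with $\nu(\hat s(v))=1$, where $v$ is the branch point associated with $x$.

The geodesics $[x,gx]$, for $g$ among the small generators, cover the core. By Lemma \ref{lem:subword}, each natural edge has polynomial diameter in $G$, and $v$ is close to $x$. So $s$ and the basis are small at $x$.

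If $[p,q]$ is a natural edge, then $[\hat s^{\pm1}p,\hat s^{\pm1}q]$ contains polynomially many branch points. This is clear if $A$ is cyclic. Otherwise each of them comes from a branch point near $[p,q]$, hence near $p$ or $q$. It follows that conjugation by $s$ has polynomial size, and that $\nu(\hat s^{\pm1}y)$ is close in $A$ to $s^{\pm1}\nu(y)s^{\mp1}$. For $y\in G$, choose $j$ with $0\le h(s^{-j}y)<h(s)$, and let $y_0$ be the flow of $s^{-j}y$ to level $0$. Then $y\mapsto s^j\nu(y_0)$ is the required left inverse.
\end{proof}

We use this lemma freely to pass between smallness in $G$, at points close to $Hx$, and smallness in $H$.

\subsection{Two statements to be proved by induction}

\begin{prop}[Axes of lifts]\label{prop:axes}
Let $G$ be a marked suspension that is ample or has a central lift.
\begin{enumerate}[(1)]
\item If a lift $\Phi$ is small at $x$, then $V_\Phi$ is generated by elements small at $x$, and every point at which $\Phi$ is small is close to $V_\Phi\bk\Phi x$.
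\item If distinct lifts $\Phi_1,\Phi_2$ are small at $x$, and $\Phi_1^ix$ is close to $\Phi_2^ix$, then $i$ is polynomial.
\end{enumerate}
\end{prop}

In (1) it follows that $Z(\Phi)$ is based at $x$. Indeed, if $Z(\Phi)=\bk g$, then $gx$ is close to some $\Phi^ix$, and heights show that $i$ is polynomial.

Now give $G$ two markings. A \emph{site} is a pair $(x,x')\in G\times G$, where $x$ is measured with the first marking and $x'$ with the second. The group $G$ acts diagonally on sites and by conjugation on lifts. A site is \emph{near} $(x,x')$ if its coordinates are close to $x$ and $x'$. A lift is \emph{near} $(x,x')$ if it is small at $x$ and at $x'$. A path is near a site if all its vertices are. We use the same word for one coordinate alone.

\begin{prop}[A graph common to both markings]\label{prop:graph}
Let $G$ be ample, with two markings. Let $\calP$ be a union of boundedly many conjugacy classes of lifts, each near some site, with $\calP\neq\emptyset$ if $F$ is cyclic. Then $G$ acts on a connected graph $\Gamma$, without inversion and with boundedly many orbits of edges. Its vertex set is the disjoint union of a set of lifts containing $\calP$ and of copies of orbits of sites, and the following hold.
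\begin{itemize}
\item[$(\Gamma1)$] The ends of each edge are near a common site. The edges joining two lifts, called \emph{flat}, form a forest, and their ends commute.
\item[$(\Gamma2)$] Two lifts of $\Gamma$ near a site are joined by a path near that site.
\item[$(\Gamma3)$] The group $\pi_1(\Gamma)$ is normally generated by loops that are each near some site.
\item[$(\Gamma4)$] For either marking alone, two vertices near a point are joined by a path of polynomial length near that point.
\end{itemize}
\end{prop}

No bound is claimed on the lengths of the paths in $(\Gamma2)$ and $(\Gamma3)$.

\begin{proof}[Proof of both propositions when $G$ has a central lift]
This case includes ample suspensions with cyclic fibre. Each marking has a central lift $\Phi_0$ that is horizontally small everywhere. If $F$ is abelian, take $t^\mu$. Otherwise $t^\mu$ induces an inner automorphism of polynomial size. So the metric on $G_0=F\times\bk{\Phi_0}$ is polynomially equivalent to the product metric. Proposition \ref{prop:axes} then reduces to the usual facts on conjugators and powers in a free group.

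Some central lift is near every site. If $G\cong\bbZ^2$, take an element of $\calP$; otherwise the central lift is unique. Let $\Gamma$ be the star joining it to the other elements of $\calP$.
\end{proof}

In the next two sections, $G$ is ample and has no central lift, and both propositions are assumed for fibres of smaller rank.

\section{Suspensions with a cyclic splitting}\label{sec:split}

\subsection{Short realizations}

A minimal $G_0$-tree is \emph{admissible} if $F$ has trivial edge stabilizers, each edge $e$ is fixed by a lift $\Phi_e$, and some vertex has non-trivial stabilizer in $F$. Such vertices, and their stabilizers in $F$, are called \emph{heavy}. The other vertices are \emph{light}, and we erase those of valence two. The edges fixed by a given lift form its \emph{cylinder}. All edges at a light vertex lie in one cylinder. A \emph{connection} is a geodesic between two heavy vertices that meets no other. It lies in one cylinder, and every edge lies on a connection with boundedly many edges.

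Thus a lift fixes an edge if and only if it normalizes two heavy groups. The incidence graph between these lifts and the heavy groups is the tree of cylinders $\calC$. It depends only on the heavy groups.

To \emph{realize} an admissible tree, replace each heavy vertex by the corresponding $T_A\subset T_0$, attach the edges to vertices of these subtrees, and map the result to $T_0$, sending edges to possibly trivial geodesics. All choices are $F$-equivariant. The realization is \emph{short} if its total length modulo $F$ is polynomial. It is then a polynomial quasi-isometry, by Lemma \ref{lem:inverse}.

In a short realization, $\Phi_e$ is horizontally small along $e$. Indeed, $e$ is horizontally close to two subtrees $T_A,T_{A'}$ that $\hat\Phi_e$ coarsely preserves. Their intersection embeds in the product of the cores, so the points close to both form a set of polynomial diameter.

\begin{lem}\label{lem:short}
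If the heavy groups of an admissible tree have cores of polynomial size, then some admissible tree with the same heavy groups has a short realization. This holds for any marked suspension.
\end{lem}

\begin{proof}
We may assume that the tree is not a point. Take a realization of least total length among all admissible trees with these heavy groups. We claim that some connection has polynomial length.

First consider two bridges, from $T_A$ to $T_{A_1}$ and to $T_{A_2}$, where a lift $\Phi_i$ normalizes $A$ and $A_i$. There is a polynomial $L$ such that, if the bridges share an initial segment of length $L$, then $\Phi_1=\Phi_2$. To see this, let $y$ be the end of that segment. The point $\hat\Phi_i(y)$ is far from $T_A$ and near the $i$-th bridge. So $\hat\Phi_1(y)$ and $\hat\Phi_2(y)$ lie in one component of $T_0\setminus T_A$. Then $\Phi_2\Phi_1^{-1}\in A$ preserves this component, and is trivial.

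Suppose all connections are longer than $4L$. Edges of length zero can then be collapsed. By minimality, no edge starts along a subtree $T_A$ to which it is attached, and two edges of one cylinder cannot be folded. So connections are realized by bridges, and consecutive connections of a reduced path cancel by less than $L$. Hence a vertex $x\in T_A$ is at distance at least $2L$ from $gx$ for all $g\in F\setminus A$. This is absurd, since some edge of $T_0$ leaves $T_A$. The claim follows.

Collapse the orbits of the edges of a short connection. The heavy groups become strictly larger as a free factor system, and still have polynomial cores. By induction we find an admissible tree for them with a short realization. Blow up each of its heavy vertices to the subtree $S'$ that was collapsed.

It remains to attach the incident edges. The lift $\Phi$ of such an edge normalizes two of the new heavy groups. So it fixed an edge before the collapse, and is elliptic in $S'$. If $S'$ is not a point, take an edge $e$ of $S'$ realized horizontally close to the attaching point. Both $\Phi$ and $\Phi_e$ are horizontally small there, so $\Phi e=\Phi\Phi_e^{-1}e$ is realized horizontally close to it too. So is the geodesic from $e$ to $\Phi e$, by Lemma \ref{lem:inverse}. This geodesic contains a vertex fixed by $\Phi$, and we attach the edge there.
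\end{proof}

For the rest of this section, $G$ has a cyclic splitting. Refine it until no vertex group with non-trivial fibre has a cyclic splitting in which the incident edge groups are elliptic. We may assume that there are at most $6n$ orbits of edges under $F$, so each edge is fixed by a lift. There is a heavy vertex, because no lift is central. The tree is therefore admissible, and $G$ acts on $\calC$.

\begin{lem}\label{lem:heavy}
For any marking, the heavy groups have cores of polynomial size.
\end{lem}

\begin{proof}
Let $\Phi$ be the lift of an edge at the vertex of $A$. It normalizes another heavy group $A'$. The projection of $T_{A'}$ to $T_A$ is a finite tree coarsely preserved by $\hat\Phi$. By the fixed point property of finite trees, $\Phi$ is horizontally small at one of its points. If $A$ is non-abelian, Lemma \ref{lem:long} and our choice of splitting give the result.

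Let $A=\bk c$. The incident lifts are not all equal to one lift $\Phi$, since the vertex group modulo $\bk\Phi$ would then act on a line and give a refinement. So there are lifts $\Phi$ and $c^j\Phi$, with $j\ne0$, that are horizontally small at points $p\in T_A$ and $y\in[p,cp]$ respectively. The point $\hat\Phi(y)$ is horizontally close to $[p,cp]$ and to $c^{-j}y$. Hence $y$ is horizontally close to $p$ or $cp$. Both lifts are then horizontally small at $y$, and so is $c^j$.
\end{proof}

Given a marking, let $S$ be the tree provided by Lemma \ref{lem:short}. Choose points $p_e$ on the realized edges, $F$-equivariantly, and put $L(e)=\bk{\Phi_e}p_e$. For a heavy vertex $v$ with group $A$, let $L(v)$ be the union of the trees $T_A$ in all levels. The normalizer $G_v$ of $A$ is ample, has smaller rank, and is based at every point of $L(v)$.

\begin{lem}\label{lem:convex}
Every $x\in G$ is close to some $L(e)$. Suppose $x$ is close to $L(a)$ and $L(b)$, where $a,b$ are edges or heavy vertices. Then $[a,b]$ has polynomial length, and $x$ is close to $L(c)$ for every edge and heavy vertex $c$ of $[a,b]$.
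\end{lem}

\begin{proof}
Choose edges $\epsilon(x)$, $G_0$-equivariantly, so that for $0\le h(x)<m$ the flow of $x$ to level $0$ is horizontally close to $p_{\epsilon(x)}$. Consider first $a=\epsilon(x)$ and $b=\epsilon(y)$, with $x,y$ adjacent. We may assume $0\le h(x)<m$ and $h(x)\le h(y)$. If $h(y)=m$, translate $y$ and $b$ by $\Phi_a^{-1}$, which fixes $a$ and is small at $x$. Now $p_a$ and $p_b$ are horizontally close, and the conclusion holds because the realization is a polynomial quasi-isometry. The same argument applies to $a$ and $\epsilon(y)$ when $y\in L(a)$. In general, concatenate these geodesics along a short path from $L(a)$ to $L(b)$.
\end{proof}

\subsection{Axes}

\begin{proof}[Proof of Proposition \ref{prop:axes}]
Let $\Phi$ be small at $x$, and apply Lemma \ref{lem:convex} to $\epsilon(x)$ and $\Phi\epsilon(x)$. If $\Phi$ is elliptic in $S$, then $x$ is close to $L(v)$ for a heavy vertex $v$ fixed by $\Phi$. If $\Phi$ is hyperbolic, its translation length is polynomial, and $x$ is close to $L(e)$ for all $e$ in a fundamental domain of its axis.

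We begin with (2). If $\Phi_1$ and $\Phi_2$ commute, apply Lemma \ref{lem:based} to $\bk{\Phi_1,\Phi_2}$. Assume that they do not. The edges $\Phi_1^i\epsilon(x)$ and $\Phi_2^i\epsilon(x)$ are close in $S$. This bounds $i$ if exactly one lift is hyperbolic. It also does if both are: their commutator fixes no edge, so their axes have polynomial overlap.

Suppose both are elliptic. If their fixed trees meet, they do so in one heavy vertex $v$. Then $x$ is close to $L(v)$, and we use induction in $G_v$. Otherwise let $e$ be the first edge of the bridge from the fixed tree of $\Phi_1$ to that of $\Phi_2$. Then $x$ is close to $L(e)$. The point $\Phi_1^ix$ is close to $L(\Phi_1^ie)$, and to $L(w)$ for a vertex $w$ fixed by $\Phi_2$. So it is close to $L(e)$, and hence to $\Phi_e^ix$ by comparing heights. The previous case applies to $\Phi_1$ and $\Phi_e$.

We turn to (1). Suppose $\Phi$ is elliptic. If it fixes only one vertex, use induction. Otherwise $V_\Phi$ has boundedly many orbits of edges in the cylinder of $\Phi$. At a heavy vertex $v$ of the cylinder, induction shows that $V_\Phi\cap G_v$ is generated by elements small at any incident $p_e$ of the cylinder. It also shows that the points close to $L(v)$ at which $\Phi$ is small are close to $(V_\Phi\cap G_v)\bk\Phi p_e$. Hence the union of the $L(e)$ over the cylinder is connected by steps of polynomial length, and every point at which $\Phi$ is small is close to it. This union consists of boundedly many orbits of $V_\Phi\times\bk\Phi$, which gives both assertions.

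Suppose $\Phi$ is hyperbolic, with axis in the cylinder of a lift $\Phi_0$. Then $\Phi$ and $V_\Phi$ lie in $Z(\Phi_0)$, and $\Phi_0$ is small wherever $\Phi$ is. The elliptic case reduces the statement to $Z(\Phi_0)$, which has a central lift.

Finally suppose the axis contains adjacent edges $e,e'$ with different lifts. Then $V_\Phi=1$. Otherwise some $c^a\Phi^b$, with $c\in V_\Phi$ and $b\ne0$, would fix the axis, contradicting Lemma \ref{lem:roots}. Up to a power of $\Phi$, a point at which $\Phi$ is small is close to $L(e)$ and $L(e')$. Any two such points are close, by (2) for $\Phi_e$ and $\Phi_{e'}$.
\end{proof}

\subsection{The graph}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
Add the lifts $\Phi_e$ to $\calP$. For each heavy vertex $v$, the set $\calP\cap G_v$ satisfies the hypothesis in $G_v$, with the two markings from Lemma \ref{lem:based}. Choose graphs $\Gamma_v$ equivariantly by induction. They meet only at the lifts $\Phi_e$, so their union $\Gamma_0$ is a tree of graphs over $\calC$.

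This graph satisfies $(\Gamma1)$ and $(\Gamma3)$. Given two of its vertices near a site, follow the corresponding geodesic of $\calC$. Apply Lemma \ref{lem:convex} for each marking. The geodesic has polynomial length, its lifts are near the site, and each coordinate of the site is close to $L(v)$ for its heavy vertices $v$. Induction in these $\Gamma_v$ gives $(\Gamma2)$, and likewise $(\Gamma4)$.

We must add the hyperbolic elements $\Phi\in\calP$. If the axis of $\Phi$ lies in the cylinder of $\Phi_0$, join $\Phi$ to $\Phi_0$ by a flat edge. This creates no loop, and $\Phi_0$ is small wherever $\Phi$ is.

Otherwise $\Phi$ is hyperbolic in $\calC$, and $Z(\Phi)=\bk g$. Choose a lift $\Psi$ on its axis in $\calC$. For each marking there is a point at which $\Phi$ is small and which is close to some $L(e)$ with $\Phi_e=\Psi$. These two points form a site $s_\Phi$. Join it to $\Phi$ and to $\Psi$, equivariantly. The new loops are generated by translates of the loop $\Phi,s_\Phi,\Psi,\dots,g\Psi g^{-1},gs_\Phi,\Phi$. It can be taken near $s_\Phi$, by $(\Gamma2)$ for $\Gamma_0$. Property $(\Gamma4)$ follows from Proposition \ref{prop:axes}(1).

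For $(\Gamma2)$, let this $\Phi$ and another lift $\Phi'$ be near $(x,x')$. Then $x$ and $x'$ are close to the corresponding coordinates of $\Phi^js_\Phi$ and $\Phi^{j'}s_\Phi$, for some $j,j'$. By Lemma \ref{lem:convex}, $\Phi'$ moves the translates of $\Psi$ by $\Phi^j$ and $\Phi^{j'}$ a polynomial distance in $\calC$. The commutator of $\Phi$ and $\Phi'$ is a non-trivial element of $F$, so it cannot fix two heavy vertices. Hence the axis of $\Phi$ has polynomial overlap with the axis or fixed tree of $\Phi'$, and $j-j'$ is polynomial. So the path from $\Phi$ to $\Gamma_0$ through $\Phi^js_\Phi$ is near $(x,x')$.
\end{proof}

\section{Suspensions without a cyclic splitting}\label{sec:unsplit}

\subsection{Placing a train track in the group}

Suppose that $G$ has no cyclic splitting. Take a maximal proper invariant free factor system. Relative to it, the monodromy has an irreducible train track representative on a minimal $F$-tree with trivial edge stabilizers. This is given by the Bestvina--Handel algorithm \cite{BH} in its form for free products \cite{CT,Lym}, which leaves no light vertex of valence two. So there are at most $3n$ orbits of edges. The stretch factor $\lambda$ is not $1$, since the tree would then be a cyclic splitting. Hence $\lambda\ge2^{1/(3n)}$. It is at most the size of the monodromy, so $\lambda$ and the entries of the transition matrix are polynomial.

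We write this as a family of trees $S_k$, $k\in\bbZ$, with an action of $G$ such that $tS_k=S_{k+1}$, and a $G$-equivariant map $f:S_k\to S_{k+1}$. It sends vertices to vertices, and its iterates are injective on edges. The action of $G$ on edges is free. Give $S_k$ the Perron--Frobenius lengths multiplied by $\lambda^{-k}$, normalized so that the lengths in $S_0$ and their inverses are polynomial. Let $\rho:S_k\to T_+$ be the maps to the limit $\mathbb R$-tree. A path is \emph{legal} if $\rho$ is injective on it. The group $G$ acts on $T_+$ by homotheties, and each lift has a unique fixed point in the completion.

The action of $F$ on $T_+$ is minimal, with trivial arc stabilizers \cite[Part II]{GJLL}. By the index inequality of \cite{GL95}, point stabilizers have smaller rank than $F$, and there are at most $6n$ orbits of directions at branch points. So each such direction $\eta$ is fixed by a unique lift $\Phi_\eta$. A point $Q$ is \emph{parabolic} if its stabilizer $F_Q$ is non-trivial. It is then a branch point, and its stabilizer $G_Q$ is ample of smaller rank.

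None of this depends on a marking. The next lemma relates it to one.

\begin{lem}\label{lem:pos}
For any marking there is a $G$-equivariant map $\pos$ from the edges of the trees $S_k$ to $G$, shifting levels by a constant, with the following properties.
\begin{enumerate}[(1)]
\item If $e'\subset f(e)$, or if $e$ and $e'$ share a light vertex, then their positions are close.
\item Each heavy group $A$ has a core of polynomial size, and edges at its vertex have positions horizontally close to $T_A$.
\item If two edges of $S_k$ have positions close to $x$, so do all edges between them. Their number is exponential, and is polynomial if the two positions are horizontally close.
\end{enumerate}
\end{lem}

\begin{proof}
A \emph{leaf} is a line in $S_k$ whose finite subpaths lie in iterated images of edges. Every edge lies on a leaf, and $f$ maps leaves to leaves with the same ends in $\partial F$. For an edge $e$, let $I_l(e)\subset T_l$ be the intersection of the lines of $T_l$ that correspond to leaves through $e$. If $e'\subset f^j(e)$, then $I_l(e')\subset I_l(e)$. By bounded cancellation, $1+|I_l(e)|$ changes by a polynomial factor when $l$ changes by one. Irreducibility then gives
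\[ \max_{e\subset S_0}|I_l(e)|\le P\cdot(1+\delta_l),\qquad\text{where }\delta_l=\min_{e\subset S_0}|I_l(e)| \]
and $P$ is polynomial.

These lengths are finite. Otherwise, for every edge, the leaves through it would share an end. These ends form finitely many $F$-orbits, which $t$ permutes. A leaf crosses some orbit of edges infinitely often, so one of these ends is fixed by some $g\ne1$ in $F$. The conjugacy class of $\bk g$ is then periodic. But the axis of $g$ is legal, so $g$ has positive translation length in $T_+$, and $t$ rescales it.

For large $l$ we have $\delta_l\ge1$, because the lines crossing a sufficiently long segment of $S_l$ cross a common edge of $T_l$. For some bounded $j$, every $f^j(e)$ contains two edges in one $F$-orbit, so $\delta_l\ge1$ implies $\delta_{l+j}>\delta_l$. Hence there is $l$ with $\delta_{l-1}=0$ and $\delta_l\ge1$. For $e\subset S_k$ the segment $I_{l+k}(e)$ is then non-empty and of polynomial length. Choose $\pos(e)$ in it, equivariantly. For bounded $j$, all edges of $f^j(e)$ have positions horizontally close to $\pos(e)t^j$.

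Let $W_j$ be the graph whose vertices are the directions at vertices of the $S_k$, and whose edges are the turns crossed by the paths $f^i(e)$ with $i\le j$. Call a component \emph{closed} if its stabilizer in $F$ is non-trivial. Partition the directions into components, merging all closed components at the same vertex. This partition for $j$ determines the one for $j+1$, and each change decreases the number of orbits of non-closed classes. So it is stationary from a bounded $j_0$ on, and $f$ maps its classes into classes.

\textbf{Claim:} \emph{there is only one class at each vertex.} Otherwise, at each vertex with several classes, insert a new edge between the vertex and each non-closed class. Then collapse the old edges. This gives non-trivial minimal $F$-trees $\hat S_k$ with trivial edge stabilizers. The map $\hat S_k\to\hat S_{k+1}$ induced by $f$ sends each edge to an edge or a vertex. It is onto by minimality, hence bijective on orbits of edges, hence an isomorphism. So $\hat S_0$ is a cyclic splitting of $G$, a contradiction.

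At a light vertex, two directions are thus joined by a path of bounded length in $W_{j_0}$. Their positions are horizontally close, which completes (1). At a heavy vertex, each direction $d$ is joined by such a path to another direction in its orbit. So some non-trivial $a_d\in A$ is horizontally small at the position of $d$, which is therefore horizontally close to $T_A$.

If $A$ is cyclic, this also bounds its core. Otherwise suppose that Lemma \ref{lem:long}, for a large enough polynomial $M$, gives a splitting $R$ of the normalizer of $A$. The unique vertex of $R$ fixed by $a_d$ is the same for $d$, for its neighbours in $W_1$, and for $f(d)$. Blow up the vertex of $A$ to $R$, $G$-equivariantly, attaching $d$ at that vertex, and collapse the old edges. As in the claim we get a cyclic splitting of $G$. This contradiction proves (2).

We now have a short realization of $S_k$ in $T_{l+k}$ that passes through the positions of its edges. Lemmas \ref{lem:inverse} and \ref{lem:subword} give (3).
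\end{proof}

We say that an edge is close to a point, or to another edge, when its position is. Every point of $G$ is the position of an edge.

\begin{lem}[Overlaps]\label{lem:overlap}
There is a polynomial $D$ such that two paths in $S_k$ whose images share an arc of length $D\lambda^{-k}$ share an edge.

Consequently, suppose that two paths lie at levels polynomially near $k$, and that their images share an arc of length $\lambda^{-k}/E$ with $E$ exponential. Then they meet edges that are close for every marking.
\end{lem}

\begin{proof}
The map $f$ is a composition of folds whose total length is at most the volume of $S_k/F$. So the image under $\rho$ of a geodesic of $S_k$ stays within $B\lambda^{-k}$ of a geodesic, with $B$ polynomial. Take points $a,b$ on one path and $a',b'$ on the other, over the ends of the arc. For $D$ large, $[a,a']$ and $[b,b']$ are separated by an edge, and both paths cross it. For the second assertion, apply $f$ polynomially many times and use Lemma \ref{lem:pos}(1).
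\end{proof}

\subsection{Straightening paths}

A point or direction $y$ of $S_k$ is \emph{periodic} if $f^j(y)\in Gy$ for some $j>0$. It is \emph{fixed} if $f^\mu(y)=\Phi y$ for a lift $\Phi$. Periodic vertices, and periodic directions at vertices, are fixed because $G$ is ample. In particular heavy vertices are fixed.

\begin{lem}\label{lem:periodic}
A periodic direction $d$ at a point over a branch point of $T_+$ is fixed.
\end{lem}

\begin{proof}
We may assume that $f^j(d)=gd$ and that $d$ is based inside an edge. Iterating a neighbourhood of this point gives a legal line $\ell$ with $f^j(\ell)=g\ell$. Its image consists of two $g$-invariant rays, in directions $\eta$ and $\eta'$. We have $\Phi_\eta^j=g^\mu=\Phi_{\eta'}^j$, so $\Phi_\eta=\Phi_{\eta'}$ by Lemma \ref{lem:roots}. A direction contains at most one $g^\mu$-invariant ray, so $\Phi_\eta$ preserves both rays. Legal lines with the same image coincide, by Lemma \ref{lem:overlap}. Hence $f^\mu(\ell)=\Phi_\eta\ell$ and $f^\mu(d)=\Phi_\eta d$.
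\end{proof}

The vertices and fixed points are called \emph{nodes}. They cut $S_k$ into \emph{segments}, which form polynomially many $F$-orbits. A fixed point of $S_0$ lies at distance $a/(\lambda^\mu\pm1)$ from a vertex, where $a$ is a sum of polynomially many edge lengths. Take as edge lengths the cofactors that give the Perron--Frobenius eigenvector, multiplied by $\lambda^{2\mu}-1$. Segment lengths in $S_0$ are then values at $\lambda$ of integer polynomials of bounded degree with polynomial coefficients. A non-zero algebraic integer has norm at least one in absolute value, so we obtain:
\begin{itemize}
\item[$(*)$] Segments of $S_0$ have lengths with polynomial inverses. Signed sums of polynomially many of these lengths take polynomially many values. A non-zero signed sum of exponentially many has an exponential inverse.
\end{itemize}

A \emph{jump} is a pair of fixed points of $S_k$ carrying fixed directions with the same image in $T_+$. A pair of nodes $(p,q)$ of $S_k$ is \emph{straight} if it is joined by a chain of segments and jumps whose image runs along $[\rho p,\rho q]$ without backtracking. The map $f$ preserves jumps and straight pairs.

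\begin{lem}\label{lem:two}
There is a polynomial $J$ such that, if $(o,p)$ and $(o,q)$ are straight, then so is $(f^Jp,f^Jq)$.
\end{lem}

\begin{proof}
Work from level $0$. Let $z$ be the median of $\rho o,\rho p,\rho q$. We may assume $z\ne\rho o$. After $j$ iterations, let $\sigma_j$ and $\sigma'_j$ be the oriented segments along which the two chains from $o$ reach $z$. Their images overlap in a non-degenerate arc ending at $z$. Their \emph{offset} is $\lambda^j$ times the signed distance between the images of their initial nodes.

After polynomially many iterations, all legal pieces between jumps are longer than $10D\lambda^{-j}$. Then the chains have a common node whose image lies within $10D\lambda^{-j}$ before $z$. Indeed, either $f^jo$ is one, or this arc has a subarc of length $D\lambda^{-j}$ over which neither chain jumps, and Lemma \ref{lem:overlap} applies. By $(*)$, the offset takes polynomially many values from then on. Since arc stabilizers are trivial, the offset and the orbits of $\sigma_j$ and $\sigma'_j$ determine the $G$-orbit of the pair. So there are polynomial $i<j$ and $g\in G$ with $g\sigma_i=\sigma_j$ and $g\sigma'_i=\sigma'_j$.

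Thus $gz=z$. The points $y\in\sigma_i$ and $y'\in\sigma_i'$ over $z$ are periodic, and so are their directions pointing back along the chains. If $y=y'$, this point is a node, since the overlap ends there. We then join the remaining parts of the two chains at $y$.

Suppose $y\ne y'$. Then $z$ is a branch point. This is clear if one of the points is heavy. Otherwise each lies on a periodic legal line; at a light vertex, iterate a turn of $W_{j_0}$ to find one. These two lines are distinct, because a legal line has only one point over $z$. So their images are distinct. Each image consists of two rays from $z$ invariant under a power of $g$, so $z$ has at least three directions. By Lemma \ref{lem:periodic}, $(y,y')$ is a jump, and we join the chains through it.
\end{proof}

Let $\Delta(p,q)$ be the least number of straight pairs in a chain from $p$ to $q$. This is a $G$-invariant metric on the nodes of each level, and
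\begin{equation}\label{eq:half}
\Delta(f^Jp,f^Jq)\le\lceil\Delta(p,q)/2\rceil .
\end{equation}
So every pair eventually becomes straight. It does so after polynomially many iterations if $\Delta(p,q)$ is exponential.

For $Q\in T_+$, let $L(Q)$ be the set of positions of the edges, in all levels, that contain a fixed point over $Q$.

\begin{lem}\label{lem:parabolic}
The fixed points of $S_k$ over $Q$ are connected by jumps, and the two directions of a jump lie on close edges. If $F_Q=1$, all edges of $S_k$ containing such a point are close to each other.

If $Q$ is parabolic, each direction at $Q$ is the image of a fixed direction of $S_k$. Moreover $G_Q$ is based at every $x\in L(Q)$, and all points of $L(Q)$ are close to $G_Qx$.
\end{lem}

\begin{proof}
Two fixed points over $Q$ eventually become straight, and the chain then consists of jumps. The map $f$ is injective on fixed points, and a jump with direction $\eta$ is the image under $f^\mu$ of its translate by the inverse of the lift fixing $\eta$. So the chain can be pulled back to $S_k$. The segments carrying the directions of a jump map to initial arcs of the same invariant ray. Their edges are close by Lemma \ref{lem:overlap}.

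Two edges at a common fixed point are close, unless that point is a heavy vertex. In that case they are close modulo its group, which is generated by elements small at their positions. There are polynomially many $F_Q$-orbits of fixed points over $Q$. Hence the positions of the edges in question form a set that is connected by polynomial steps and has polynomially many $F_Q$-orbits. This gives the metric assertions.

It remains to find a fixed direction over a direction $\eta$ at a parabolic point $Q$. Take nodes $o,p,q$ whose images lie in three directions at $Q$, the first being $\eta$. Iterate until $(o,p)$ and $(o,q)$ are straight. The proof of Lemma \ref{lem:two} gives a node over $Q$ with a direction over $\eta$. This direction becomes periodic, hence fixed, and can be pulled back to any level.
\end{proof}

\subsection{Axes}

In the next two lemmas, $x$ and $x'$ are measured with two markings, which may be equal.

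\begin{lem}\label{lem:twopoints}
Let $Q_1\ne Q_2$ be points of the completion of $T_+$. Suppose that each is fixed by a lift small at $x$, and by a lift small at $x'$. Then some edge is close to both $x$ and $x'$.
\end{lem}

\begin{proof}
Let $\Phi_1,\Phi_2$ be the lifts small at $x$, and let $p\in S_k$ be a node on an edge close to $x$. By Lemma \ref{lem:pos}(3), $\lambda^kd(\rho p,\Phi_i\rho p)$ is exponential. Since $\Phi_i$ is a contraction, so is $\lambda^kd(\rho p,Q_i)$.

We also need a lower bound for $d(Q_1,Q_2)$. Put $g=\Phi_1^{-1}\Phi_2$. If $g$ is elliptic, its unique fixed point is not $Q_1$, so $g\cdot\Phi_1^{-1}g\Phi_1$ is hyperbolic, and we replace $g$ by it. Now $g\in F$ is small at $x$. Its translation length is positive and at most a polynomial multiple of $d(Q_1,Q_2)$. This length equals $d(\rho p,g^2\rho p)-d(\rho p,g\rho p)$. Both pairs become straight after polynomially many iterations. By $(*)$, the inverse of $\lambda^kd(Q_1,Q_2)$ is exponential.

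So $k$ is polynomially near $-\log_\lambda d(Q_1,Q_2)$. For some polynomial $j$, the image of $[\Phi_1^jp,\Phi_2^jp]$ covers the middle third of $[Q_1,Q_2]$. All edges of this geodesic are close to $x$. Do the same for $x'$, and apply Lemma \ref{lem:overlap}.
\end{proof}

\begin{lem}\label{lem:onelift}
Let a lift $\Phi$ with fixed point $Q$ be small at $x$ and at $x'$. Either some edge is close to $x$ and to $\bk\Phi x'$, or $Q$ is parabolic and each of $x,x'$ is close to $L(Q)$ for its marking.
\end{lem}

\begin{proof}
Translate $x'$ by a power of $\Phi$ so that there are nodes $p,q$ in one level, on edges close to $x$ and to $x'$ respectively. For polynomial $j$, the distances $\Delta(\Phi^jp,f^{\mu j}p)$ and $\Delta(\Phi^jq,f^{\mu j}q)$ are exponential. By \eqref{eq:half},
\[ \Delta(p,q)=\Delta(\Phi^Jp,\Phi^Jq)\le E+\lceil\Delta(p,q)/2\rceil \]
with $E$ exponential. After polynomially many iterations we may therefore assume that $(p,q)$ is straight.

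The arc $[\rho p,\rho q]$ is covered by $[\rho p,\Phi^j\rho p]$, $\Phi^j[\rho p,\rho q]$ and $[\Phi^j\rho q,\rho q]$. For some polynomial $j$, the middle arc is shorter than a third of any segment of the chain. So a third of each segment is covered by the image of $[f^{\mu j}p,\Phi^jp]$ or of $[f^{\mu j}q,\Phi^jq]$. By Lemma \ref{lem:overlap}, each segment lies on an edge close to $x$ or to $x'$.

List the edge at $p$, the edges of the chain, and the edge at $q$. Some edge close to $x$ is followed by one close to $x'$. By Lemmas \ref{lem:pos} and \ref{lem:parabolic}, these two edges are close for both markings, unless they contain fixed points over a common parabolic point $z$. In that case $x$ and $x'$ are close to $L(z)$, and we are done if $z=Q$. If $z\ne Q$, then $G_z$ contains a lift small at $x$ and one small at $x'$, so Lemma \ref{lem:twopoints} applies to $z$ and $Q$.
\end{proof}

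\begin{proof}[Proof of Proposition \ref{prop:axes}]
The group $V_\Phi$ fixes the fixed point $Q$ of $\Phi$. If $Q$ is not parabolic, (1) is Lemma \ref{lem:onelift}. If it is, let $x'$ be the image of $x$ under the retraction to an orbit of $G_Q$ in $L(Q)$, given by Lemma \ref{lem:based}. Then $\Phi$ is small at $x'$, so $x$ is close to $L(Q)$ by Lemma \ref{lem:onelift}. We conclude by induction in $G_Q$.

In (2), if the lifts have the same fixed point, it is parabolic and induction applies. Otherwise both lifts are small at $x$ and at $\Phi_1^ix$. These points are close by Lemma \ref{lem:twopoints}, so $i$ is polynomial.
\end{proof}

\subsection{The graph}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
The two positions of an edge $e$ form a site $s(e)$. For each direction $\eta$ at a parabolic point, choose fixed directions over $\eta$ in every level. We take the chosen family to be invariant under $G$ and $f$, with boundedly many $G$-orbits. These directions, and all directions at heavy vertices, are called \emph{ports}. A port over $\eta$ becomes fixed after boundedly many iterations, so $\Phi_\eta$ is near the site of its edge.

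For parabolic $Q$, choose equivariantly by induction a graph $\Gamma_Q$ for $G_Q$ that contains $\calP\cap G_Q$ and the lifts $\Phi_\eta$ at $Q$. These graphs are disjoint. Let $\Gamma_0$ consist of the $\Gamma_Q$, the sites $s(e)$, and the following edges:
\begin{itemize}
\item from $s(e)$ to $s(e')$, if $e$ and $e'$ share a light vertex;
\item from $s(e)$ to $s(e')$, if $e'$ is the first or last edge of $f(e)$;
\item from $s(e)$ to $\Phi_\eta$, if $e$ contains a port over $\eta$.
\end{itemize}
If $s(e)$ and $s(e')$ are near a site, they are joined by a path near it. Indeed, raise the lower edge to the level of the other and follow the geodesic between them, using $(\Gamma2)$ for some $\Gamma_Q$ at each heavy vertex.

\emph{Loops of $\Gamma_0$.} By $(\Gamma2)$ and $(\Gamma3)$ for the $\Gamma_Q$, we may collapse each $\Gamma_Q$ to a point. Modulo loops near sites, the paths just described push any edge of $\Gamma_0$ up one level. So any loop can be pushed into a single level. Since $S_k$ is a tree, the loops there are generated by triangles at light vertices and by geodesics between two ports over the same $Q$. By Lemma \ref{lem:parabolic}, two such ports are joined by a sequence of ports in which consecutive ones lie at the same heavy vertex or on edges close for both markings. The first case gives a trivial loop, and the second a loop near a site. This proves $(\Gamma3)$ for $\Gamma_0$.

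\emph{The remaining lifts.} Let $\Phi\in\calP$ have a non-parabolic fixed point. By Lemma \ref{lem:onelift}, it is near some $s(e_\Phi)$. Join these two vertices, equivariantly, to obtain $\Gamma$. The group $Z(\Phi)$ is cyclic, and its generator $g$ is small at both positions of $e_\Phi$. So the new loop through $\Phi$, $s(e_\Phi)$ and $s(ge_\Phi)$ can be taken near $s(e_\Phi)$. Thus $(\Gamma1)$ and $(\Gamma3)$ hold.

\emph{Property $(\Gamma2)$.} Let distinct lifts $\Phi,\Phi'$ of $\Gamma$ be near a site. If they have the same fixed point $Q$, use $\Gamma_Q$. Otherwise Lemma \ref{lem:twopoints} lets us assume that the site is some $s(e)$. It is enough to join $\Phi$ to $s(e)$.

Suppose the fixed point $Q$ of $\Phi$ is not parabolic. For each marking, $e$ is close to $\Phi^je_\Phi$ for some $j$. The levels of $e$ and $e_\Phi$ determine $j$ up to polynomial error, so one $j$ serves for both.

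Suppose $Q$ is parabolic, and let $p$ be an end of $e$ not over $Q$. There are fixed points $y,y'$ over $Q$, on edges close to $e$ for the first and second marking respectively. After polynomially many iterations, $p,y,y'$ lie in one level and $(p,y)$ is straight. The last segment $\sigma$ of the chain ends at a fixed point over $Q$. Its image is covered by the images of both $[p,y]$ and $[p,y']$. By Lemma \ref{lem:overlap}, its edge is close to $e$ for both markings. The direction of $\sigma$ at its end becomes fixed after boundedly many iterations, and then forms a jump with a port. So we reach a lift $\Phi_\eta$ by a path near $s(e)$, and finish in $\Gamma_Q$.

\emph{Property $(\Gamma4)$.} Use one marking. If a vertex of $\Gamma_Q$ is near $x$, then $x$ is close to $L(Q)$, hence to the edge of a port, and induction joins the vertex to that edge. A lift $\Phi$ outside $\Gamma_0$ is adjacent to some $s(\Phi^je_\Phi)$ near $x$. Finally, to join two edges close to $x$, follow a short path in $G$ one generator at a time. After bringing two consecutive edges to the same level, their positions are horizontally close. By Lemma \ref{lem:pos}(3) and induction, each step costs a path of polynomial length.
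\end{proof}

Propositions \ref{prop:axes} and \ref{prop:graph} are now proved in all cases.

\section{A Whitehead problem in virtually free groups}\label{sec:local}

\subsection{Statement}

Let $W$ be a group with a free normal subgroup $V$ of rank at most $n$, such that $W/V$ is cyclic of bounded order. Let $O$ be a free $W$-set with boundedly many orbits, whose elements we call \emph{objects}. Suppose that boundedly many orbits of pairs of objects are \emph{marked}.

Let $\calG$ be the group of pairs $(\chi,\zeta)$ of the following kind. The map $\chi$ is an automorphism of $W$ inducing the identity on $W/V$. The map $\zeta:O\to O$ is $\chi$-equivariant, $\zeta(o)=u_oo$ with $u_o\in V$, and $u_o=u_{o'}$ for every marked pair $(o,o')$.

Suppose that $c\in V$ is non-trivial and not a proper power, and that $(o,co)$ and $(o',co')$ are marked. Then $u_o$ and $u_{o'}$ both conjugate $c$ to $\chi(c)$, so $u_{o'}=u_oc^y$ for an integer $y$. This \emph{twisting number} is a homomorphism $\calG\to\bbZ$. Fix boundedly many twisting numbers, and let $\tau$ be the vector they form.

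A \emph{geometry} is a minimal $W$-tree without inversion, on which $V$ acts freely with boundedly many orbits of edges, together with an equivariant map from $O$ to its vertices. Two geometries are \emph{comparable} if there is an equivariant polynomial quasi-isometry between them that respects $O$ up to polynomial error. We use the same word for trees without objects. For $\gamma\in\calG$, let $X^\gamma$ be the geometry obtained by precomposition.

\begin{prop}\label{prop:local}
Let $X,X'$ be geometries in which the marked pairs are close. There are a subgroup $\Lambda\le\tau(\calG)$, generated by vectors of polynomial norm, and a vector $y_0\in\Lambda$ with the following property. For each $y\in\Lambda$ close to $y_0$, some $\gamma\in\calG$ with $\tau(\gamma)=y$ makes $X$ and $X'^\gamma$ comparable.
\end{prop}

There is nothing to prove if $V=1$, so we assume $V\neq1$.

\subsection{Invariant trees}

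The first lemma is a quantitative form of Nielsen realization. Structure trees are used for a similar purpose in \cite{SW}.

\begin{lem}\label{lem:cuts}
\begin{enumerate}[(1)]
\item Suppose a Cayley graph of $W$ of bounded valence is polynomially quasi-isometric, $V$-equivariantly, to a Cayley tree of $V$. Then it is polynomially quasi-isometric, $W$-equivariantly, to the tree of a geometry.
\item Let $\calA$ be a $W$-invariant free factor system of $V$ with cores of polynomial size in a geometry $X$. Then the tree $X$ is comparable to the tree of a geometry in which the groups of $\calA$ have disjoint minimal subtrees.
\end{enumerate}
\end{lem}

\begin{proof}
A $k$-cut in a connected $W$-graph is a set of vertices with at most $k$ boundary edges. By \cite[Theorem II.2.20]{DD}, there are increasing invariant nested families $E_k$ of $k$-cuts, each the edge set of a $W$-tree, such that $E_k$ generates the same Boolean algebra as all $k$-cuts. If a $k$-cut separates the two ends of an element of $V$, then so does a member of $E_k$, and the element is hyperbolic in this tree.

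For (1), the edges of the Cayley tree give $k$-cuts with $k$ polynomial. So $V$ acts freely on the tree of $E_k$. Pass to the minimal subtree and erase superfluous vertices of valence two. Each $V$-orbit of cuts has at most $k$ members whose boundary contains a given edge. So the map from the graph to this tree is polynomially Lipschitz, and Lemma \ref{lem:inverse} applies.

For (2), attach to $X$ a disjoint copy of each minimal subtree, joining each vertex of the copy to its original. Lemma \ref{lem:short}, applied to $V\times\bbZ$, gives a free splitting with heavy groups $\calA$ and a short realization. Our graph maps to it, equivariantly and polynomially Lipschitz, with each copy sent to a vertex. Its edges give $k_1$-cuts that divide no copy, with $k_1$ polynomial. Replace each edge of a copy by $k_1+1$ parallel edges. The non-trivial vertex stabilizers of $V$ in the tree of $E_{k_1}$ are then exactly the groups of $\calA$. The edges of $X$ give $k_2$-cuts for a polynomial $k_2\ge k_1$. The tree of $E_{k_2}$ collapses to that of $E_{k_1}$, and we finish as in (1).
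\end{proof}

\subsection{A complex in the product of two trees}

Let $Y_0$ be an invariant subgraph of $X\times X'$ with polynomially many $V$-orbits of edges. Enlarge it to a connected cocompact invariant subgraph. Then replace the fibre over each vertex and edge of $X$ by its convex hull. This gives a contractible cocompact square complex. As long as some edge outside $Y_0$ lies in exactly one square, collapse the orbit of that square through that edge. This is legitimate because the stabilizer of a square fixes it pointwise. Call the result $C$.

Let $Y$ be the union of $Y_0$ and the edges lying in at least three squares. Let $\Sigma$ be the surface obtained from the disjoint squares of $C$ by gluing them along their common sides outside $Y$.

\begin{lem}\label{lem:core}
The graph $Y$, the boundary $\partial\Sigma$, and the union of the compact components of $\Sigma$ have polynomially many $V$-orbits of cells.
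\end{lem}

\begin{proof}
The midlines of the squares in either direction form a forest of finite trees, freely permuted by $V$. Its leaves lie in $Y_0$. In a finite tree, the valences that are at least three add up to at most three times the number of leaves. This bounds $Y$ and $\partial\Sigma$. A compact component is the only $2$-chain modulo $2$ in $X\times X'$ with its boundary. So its area is at most the square of its boundary length.
\end{proof}

\begin{lem}\label{lem:gen}
Let $A\le V$ be non-trivial of rank at most $n$, and generated by polynomially many elements small at a vertex of $X\times X'$. Then its minimal subtrees in $X$ and $X'$ are comparable.
\end{lem}

\begin{proof}
Carry out the construction with $A$ in place of $W$ and $V$, and with a connected $Y_0$ given by the generators. Add the compact components of $\Sigma$ to $Y$, and let $Y^+$ be the component of the result that contains $Y_0$. A cycle of $Y^+$ bounds a finite chain modulo $2$ in $C$. This chain is constant, hence zero, on each non-compact component of $\Sigma$. So $H_1(Y^+;\bbZ/2)=0$.

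Collapsing the components of the fibres of $Y^+\to X$ therefore gives a tree. It has polynomial covolume, so it is polynomially quasi-isometric to the minimal subtree in $X$ by Lemma \ref{lem:inverse}. The collapsed sets embed in $Y^+/A$, so $Y^+$ is too. The same holds for $X'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

We modify $X'$ in three steps by elements of $\calG$. Their twisting vectors will be sums of vectors of $\tau(\calG)$ of polynomial norm. We let $\Lambda$ be generated by these short vectors, and $y_0$ be the total twisting vector.

\textbf{Step 1: surfaces.} Let $Y_0$ consist of the images of the objects in $X\times X'$ and of shortest paths joining the marked pairs. The complex $C$ is a graph of spaces. Its vertex spaces are the components of $\Sigma$ and those of $Y\cup C^{(0)}$. Its edge spaces are the boundary components and interior vertices of $\Sigma$, and the edges of $C$ outside $Y$ that lie in no square. Since $C$ is simply connected, the underlying graph $\calS$ is a tree. Boundary lines of $\Sigma$ have infinite cyclic stabilizers in $V$, and the other edges of $\calS$ have trivial ones. Collapsing the former gives a $W$-invariant free factor system $\calA$ of $V$.

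Let $\Sigma_1$ be a non-compact component of $\Sigma$, with stabilizers $W_1\le W$ and $V_1\le V$. A simple closed curve in $\Sigma_1$ bounds a finite chain modulo $2$ in $C$, so it separates $\Sigma_1$ and has a compact side. Capping the boundary circles of $\Sigma_1$ with discs thus gives a simply connected surface. Its quotient $P$ by $V_1$ is compact, with fundamental group $V_1$. The rank of $V_1$ is at most $n$, by additivity of the Euler characteristic in a splitting over cyclic groups. Choose a $W_1/V_1$-invariant set of boundedly many \emph{base vertices} on $\partial P$, meeting each component and containing the fixed points of its reflections.

Extend the projection to $X$ over the caps by coning equivariantly. The preimages of the midpoints of edges give an invariant system of disjoint arcs and trivial circles in $P$. The arcs cut $P$ into discs, because $V_1$ acts freely on $X$. Slide their ends equivariantly to base vertices, and collapse monogons and bigons. We get an invariant cell decomposition of $P$ with boundedly many cells. Each of its edges is homotopic to an arc that maps to a point, extended by two boundary paths, or lies in the boundary. So it has polynomial length in $X$ after tightening. In the same way we get a decomposition for $X'$.

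There are boundedly many types of surfaces with such an action, base vertices and decomposition. Consider the equivariant homeomorphisms that fix $\partial P$ pointwise and act on each finite subgroup of $W_1$ as conjugation by an element of $V_1$. They have bounded index in the equivariant mapping class group of $P$ with its base vertices. So one of them carries the edges of the first decomposition to paths homotopic to paths of bounded length in the second. It acts on each incident edge group of $\calS$ as a conjugation. Hence it extends to an element of $\calG$ that acts as a single element of $V$ on each component of the complement in $\calS$ of the orbit of $\Sigma_1$.

Apply these elements to $X'$, for all orbits of non-compact components. Each $A\in\calA$ acts on a connected graph made of components of $Y$ and edges of the decompositions. This graph has polynomially many orbits of edges, and they now have polynomial length in both trees. By Lemma \ref{lem:gen}, the two minimal subtrees of $A$ are comparable.

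Consider the twisting number for $(o,o',c)$. The objects lie in vertices of $\calS$ fixed by $c$. A surface between them has two boundary lines preserved by $c$, so its quotient is an annulus. Only annuli therefore contribute. For an annulus, our homeomorphism is a power of one of the same kind that is a bounded power of the Dehn twist. Two strips preserved by $c$ and lying in one $V$-orbit are equal, so there are polynomially many. Hence this bounded power has a twisting vector of polynomial norm.

\textbf{Step 2: the free part.} By Lemma \ref{lem:cuts}(2), we may assume that in each tree the minimal subtrees of the groups of $\calA$ are disjoint. By Step 1, we may further replace $X'$ by a comparable geometry so that these subtrees form the same $W$-forest in both.

The quotient of such a tree by $V$ is a graph of bounded size, with a subgraph and an action of $W/V$. There are boundedly many types of these data. So the triple formed by $W$, $V$ and the forest has boundedly many types, and its automorphism group has boundedly many orbits of such trees. The same is true of the subgroup of bounded index that acts trivially on $W/V$ and on the quotient of the forest by $V$, and acts on each finite subgroup as conjugation by an element of $V$. Hence an automorphism in this subgroup makes the two trees quasi-isometric with bounded constants.

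This automorphism acts on each component of the forest as an element of $V$. The stabilizer of a component of the graph of marked pairs is finite or preserves a component of the forest. So we obtain an element of $\calG$, and its twisting vector is zero.

\textbf{Step 3: the objects.} We may now assume that the two trees are equal. Let $U$ be the stabilizer of the component of an object $o$ in the graph of marked pairs. It is generated by boundedly many elements, each small at both images of $o$. These two images are close modulo the centralizer of $U$ in $V$:
\begin{itemize}
\item If $U$ is finite, they are close to its fixed tree, whose quotient by this centralizer embeds in $X/V$.
\item If $U\cap V$ is non-abelian, they are close to the axes of two short non-commuting elements.
\item If $U\cap V$ is infinite cyclic, they are close to its axis, which has polynomial period. Either $U$ centralizes $U\cap V$, or a generator reverses the axis and both images are close to its fixed point on the axis.
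\end{itemize}
Moving each orbit of components by such a centralizing element makes the geometries comparable. A component involved in a twisting number for $c$ has centralizer $\bk c$ or $1$. Moving it by $c$ changes each twisting number by at most two.

\textbf{Step 4: other values of $y$.} Let $y-y_0=\tau(\gamma_1)$ have polynomial norm, and apply $\gamma_1$ to the geometry just obtained. For each chosen twisting number, translate $o'$ by a power of $c$ so that $o$ and $o'$ are close in $X$. They are also close in the new geometry, because $c$ is small at both objects and $y-y_0$ is polynomial. Mark these pairs too, and repeat Steps 1 to 3. The resulting element has twisting vector zero. \qed

\section{Shortening an isomorphism}\label{sec:global}

We now prove Theorem \ref{thm:main}. Use a fibre and orientation preserving isomorphism to identify $\bbT_\alpha$ and $\bbT_\beta$ with one group $G$ having two markings. We must find a height-preserving automorphism that is polynomially bi-Lipschitz from the first metric to the second.

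Take $\Gamma$ from Proposition \ref{prop:graph}. For $\Out(F_n)$ we use $\calP=\emptyset$; if $\Gamma$ is a point, we join it to the orbit of the site $(1,1)$. For $\Aut(F_n)$ the two markings share the element $t$. We then let $\calP$ be the conjugacy class of $t^m$, and join $t^m$ to the site $(1,1)$, equivariantly. These extra leaves do not affect the properties of $\Gamma$.

\subsection{Automorphisms from local data}

Let $e$ be a flat edge from $\Phi$ to $\Phi'$. Write $\Phi'=c_e^{d_e}\Phi$, where $c_e\in V_\Phi$ is not a proper power. The stabilizer $G_e$ is free abelian on $c_e$ and an element $a_e$ with $a_e^k=c_e^j\Phi$, $0\le j<k$. By Proposition \ref{prop:axes} and Lemma \ref{lem:cuts}(1), each marking gives a tree for $W=Z(\Phi)/\bk\Phi$. Distance in this tree, plus difference of heights, is polynomially equivalent to distance in $G$ on the points where $\Phi$ is small. A point where both lifts are small is close to the axis of $c_e$. Hence $d_e$ is polynomial, $c_e$ and $a_e$ are small at any such point, and any two such points are close modulo $G_e$.

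Give each edge $e$, equivariantly, a free transitive $G_e$-set of \emph{frames}. A non-flat edge is its own frame. To each frame $o$ assign, equivariantly, a site $(x(o),x'(o))$ near both ends of its edge. If an end is a site, we use that end. For a flat edge, we translate $x'(o)$ by a power of $\Phi$ so that the two heights differ by at most $m$.

By $(\Gamma3)$, $\pi_1(\Gamma)$ is normally generated by an invariant family of simple circuits, each near a site. Each circuit passes through a site, because flat edges form a forest. A \emph{relator} is such a circuit with a chosen site $p$ on it. A \emph{corner} is a relator with a chosen lift on it. We assign the site $p$ to the corner.

At a lift $\Phi$ we use Section \ref{sec:local}, with $V=V_\Phi$. The objects are the frames and corners at $\Phi$, modulo $\bk\Phi$. The marked pairs are:
\begin{itemize}
\item $(o,c_eo)$ and $(o,a_eo)$, where $o$ is a frame of a flat edge $e$, or a corner whose circuit uses $e$ at $\Phi$;
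\item $(\kappa,e)$, where $\kappa$ is a corner whose circuit uses the non-flat edge $e$ at $\Phi$;
\item for $\Aut(F_n)$, the pair $(e,te)$, where $e$ is the added edge.
\end{itemize}
The two markings give two geometries in which these pairs are close. A corner $\kappa$ and one of its flat edges $e$ have a twisting number $y(\kappa,e)$, defined by $u_\kappa=u_oc_e^{y(\kappa,e)}$ for a frame $o$ of $e$. An element $(\chi,\zeta)$ determines a height-preserving automorphism of $Z(\Phi)$, and a map $o\mapsto u_oo$ on frames.

Choose such an element for each orbit of lifts. Choose also an integer $b(p)$ for each orbit of sites, equal on adjacent sites. These data define an automorphism of the graph of groups $\Gamma/G$, which is $\chi$ on vertex groups and the identity on edge groups. Its correction terms at a lift $\Phi$ are $u_o$ for a flat edge, and $u_o\Phi^{b(p)}$ for an edge to a site $p$.

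Let $\tilde G$ be the fundamental group of this graph of groups. It acts on the universal cover $\tilde\Gamma$, and is an extension of $G$ by $\pi_1(\Gamma)$. We obtain an automorphism $\tilde\psi$ of $\tilde G$, and a $\tilde\psi$-equivariant automorphism of $\tilde\Gamma$ and its frames. It moves flat frames by elements of height $0$, and each site $p$, with its edges, by an element of height $mb(p)$. So $\tilde\psi$ preserves heights.

\begin{lem}\label{lem:descend}
Suppose that on each relator $b$ takes a constant value, and that
\begin{equation}\label{eq:linear}
y(\kappa,e)-y(\kappa',e)=d_e\,b
\end{equation}
for each flat edge $e$ of the relator, with corners $\kappa$ at $\Phi$ and $\kappa'$ at $\Phi'$. Then $\tilde\psi$ descends to an automorphism $\psi$ of $G$.
\end{lem}

\begin{proof}
Follow the relator in $\tilde\Gamma$. At a corner $\kappa$, the map agrees on both edges with one element $g_\kappa\in\tilde G$. It sends a frame $o$ of a flat edge $e$ to $g_\kappa c_e^{-y(\kappa,e)}\Phi^{-b}o$. So \eqref{eq:linear} says exactly that $g_\kappa=g_{\kappa'}$. Across a non-flat edge the corresponding equality is automatic, since the stabilizer is trivial. The map thus agrees with a single element of $\tilde G$ on the whole path, including the sites at its ends. Hence $\tilde\psi$ sends each relator to a conjugate, and preserves $\pi_1(\Gamma)$.
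\end{proof}

\subsection{Boundedly many constraints}

So far there may be too many corners to apply Proposition \ref{prop:local}. We use the following theorem of Guirardel and Levitt \cite[Theorem 1.5 and Corollary 1.6]{GL15}. A \emph{McCool group} is the subgroup of $\Out(V)$ acting as a conjugation on each member of a given family of subgroups. Strictly decreasing chains of McCool groups have bounded length.

\begin{lem}\label{lem:few}
There are boundedly many orbits of corners, and boundedly many equations \eqref{eq:linear} between them, with the following property. Local data defined on the frames and these corners, satisfying these equations with $b$ constant on relators, extend to data satisfying the hypothesis of Lemma \ref{lem:descend}.
\end{lem}

\begin{proof}
Start with the group $\calG$ at $\Phi$ for frames only. Consider conditions of three kinds: $u_o=u_{o'}$ for two given frames; $\chi$ is conjugation by $u_o$ on a given subgroup; $\chi$ is conjugation by some element of $V$ on a given subgroup $U$ with $U\cap V$ non-abelian.

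Chains of subgroups defined by adding such conditions have bounded length. Indeed, the first kind partitions the frames into boundedly many orbits of classes. The first two kinds together say that $u_o$ is constant on each class and that $\chi$ is conjugation by $u_o$ on some subgroup $U_o$. The following change only boundedly often: the number of orbits of classes, the images of the $U_o$ in $W/V$, and whether each $U_o\cap V$ is trivial, cyclic or non-abelian. Between such changes, enlarging a cyclic $U_o\cap V$ has no effect, because roots are unique in $V$. When $U\cap V$ is non-abelian, $\chi$ is a conjugation on $U$ as soon as it is one on $U\cap V$, and the conjugator is unique. So every other strict decrease is a strict decrease of a McCool group.

Extending to a given corner is a conjunction of such conditions. Hence boundedly many corners ensure that the data extend to all corners. The extension is unique, except at a corner between two flat edges $e,e'$ with $\bk{c_e}=\bk{c_{e'}}$. There we take $c_e=c_{e'}$; the difference $y(\kappa,e)-y(\kappa,e')$ is determined, and either term can be chosen freely.

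Call a maximal sequence of consecutive flat edges of a relator with the same $c$ a \emph{run}. The equations along a run can be satisfied if and only if their sum is. Runs have bounded length. Indeed, two edges of a run in one $G$-orbit differ by an element of the normalizer of $\bk c$, which contains $\bk{c,\Phi}$ with index at most $m$.

The summed equations involve $b$ and the determined twisting numbers and differences. The vanishing of any one of the latter is again a condition of our three kinds. So these homomorphisms span a space of bounded dimension, and boundedly many of the summed equations imply the rest. We keep the corners and equations of these runs.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Keep only these corners and equations, and apply Proposition \ref{prop:local} at each orbit of lifts. Let $\Lambda$ be the product of the resulting groups, and $y_0\in\Lambda$ the resulting vector. For a site $p=(x,x')$, let $b_0(p)$ be an integer nearest to $(h(x)-h(x'))/m$. Consider the homogeneous system in $y\in\Lambda$ and $b$ formed by the kept equations and by the equalities $b(p)=b(q)$, for sites that are adjacent or lie on a common relator.

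\textbf{Claim:} \emph{$(y_0,b_0)$ satisfies this system up to polynomial error.} This is clear for the equalities, since $p$ is near $q$. Consider \eqref{eq:linear} for a relator with site $p=(x,x')$, and write $b_0=b_0(p)$. Choose a frame $o$ of $e$ with $x(o)$ close to $x$. Then $\kappa$ and $o$ are close in the first geometry at $\Phi$. By Proposition \ref{prop:local} for $y_0$, the objects $c_e^{y_0(\kappa,e)}\kappa$ and $o$ are close in the second. Comparing heights, $c_e^{y_0(\kappa,e)}\Phi^{b_0}x'$ is close to $x'(o)$. The same holds with $\kappa'$ and $\Phi'$. Hence the power of $c_e$ with exponent
\[ y_0(\kappa,e)-y_0(\kappa',e)-d_eb_0 \]
is small at $x'(o)$. By Lemma \ref{lem:based} this exponent is polynomial, which proves the claim.

The group $\Lambda$ has bounded rank and is generated by vectors of polynomial norm, so it has a basis of such vectors. In this basis, the system for $(y-y_0,b-b_0)$ has bounded size, and its coefficients and constant terms are polynomial. It has an integer solution, given by $(y,b)=(0,0)$. So it has one of polynomial norm \cite{GS}. Fix this solution. Proposition \ref{prop:local} provides local data with twisting vector $y$ that make the geometries comparable. Lemmas \ref{lem:few} and \ref{lem:descend} then give a height-preserving automorphism $\psi$ of $G$, with an equivariant map on frames.

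For every frame $o$, the heights of $x(o)$ and $x'(\psi o)$ differ by a polynomial amount. For flat frames this holds by their choice, and for the others because $b$ is close to $b_0$. Together with comparability, this shows that for frames $o_1,o_2$ at a common lift,
\[ x(o_1)\text{ is close to }x(o_2)\quad\Longleftrightarrow\quad x'(\psi o_1)\text{ is close to }x'(\psi o_2). \]
For frames at a common site, both sides always hold.

Take a frame $o$ with $x(o)=1$, and put $g=x'(\psi o)$. Let $a$ be a generator of the first marking. By $(\Gamma4)$, the frames $o$ and $ao$ are joined by a sequence of polynomially many frames, consecutive ones sharing a vertex, with all first coordinates close to $1$. So $g$ is close to $x'(\psi(ao))=\psi(a)g$. That is, $g^{-1}\psi(a)g$ has polynomial length in the second marking. Exchanging the markings, $\psi^{-1}(ga'g^{-1})$ has polynomial length in the first marking for each generator $a'$ of the second. The automorphism $a\mapsto g^{-1}\psi(a)g$ is the one we want.

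For $\Aut(F_n)$, take for $o$ the added edge at $(1,1)$. Then $\psi o=go$. Since $(o,to)$ is marked, $\psi(t)=gtg^{-1}$, so our automorphism fixes $t$. \qed

{\small
\begin{thebibliography}{AGHW26}
\bibitem[AKB12]{AKB} Y. Algom-Kfir and M. Bestvina. Asymmetry of outer space. \emph{Geom. Dedicata} 156 (2012).
\bibitem[AGHW26]{AGHW} N. Andrew, Y. Guerch, C. Horbez and R. D. Wade. Finiteness properties of centralisers in $\Out(F_N)$ and automorphisms of free-by-cyclic groups. arXiv:2611.04581.
\bibitem[Bar25]{Bar} G. Bartlett. The conjugacy problem in $\Out(F_m)$ when the polynomial restrictions are non-growing. arXiv:2507.13050.
\bibitem[BH92]{BH} M. Bestvina and M. Handel. Train tracks and automorphisms of free groups. \emph{Ann. of Math.} 135 (1992).
\bibitem[BV05]{BV} M. R. Bridson and K. Vogtmann. Automorphism groups of free groups, surface groups and free abelian groups. arXiv:math/0507612.
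\bibitem[CMP14]{CMP} M. Clay, J. Mangahas and A. Pettet. An algorithm to detect full irreducibility by bounding the volume of periodic free factors. arXiv:1402.7342.
\bibitem[CL99]{CL} M. M. Cohen and M. Lustig. The conjugacy problem for Dehn twist automorphisms of free groups. \emph{Comment. Math. Helv.} 74 (1999).
\bibitem[CT94]{CT} D. J. Collins and E. C. Turner. Efficient representatives for automorphisms of free products. \emph{Michigan Math. J.} 41 (1994).
\bibitem[Dah16]{Dah} F. Dahmani. On suspensions and conjugacy of hyperbolic automorphisms. \emph{Trans. Amer. Math. Soc.} 368 (2016).
\bibitem[DFMT23]{DFMT} F. Dahmani, S. Francaviglia, A. Martino and N. Touikan. The conjugacy problem for $\Out(F_3)$. arXiv:2311.04010.
\bibitem[DT21]{DT21} F. Dahmani and N. Touikan. Reducing the conjugacy problem for relatively hyperbolic automorphisms to peripheral components. arXiv:2103.16602.
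\bibitem[DT23]{DT23} F. Dahmani and N. Touikan. Unipotent linear suspensions of free groups. arXiv:2305.11274.
\bibitem[DD89]{DD} W. Dicks and M. J. Dunwoody. \emph{Groups acting on graphs.} Cambridge University Press, 1989.
\bibitem[FH11]{FH11} M. Feighn and M. Handel. The recognition theorem for $\Out(F_n)$. \emph{Groups Geom. Dyn.} 5 (2011).
\bibitem[FH19]{FH19} M. Feighn and M. Handel. The conjugacy problem for UPG elements of $\Out(F_n)$. arXiv:1906.04147.
\bibitem[FP06]{FP} K. Fujiwara and P. Papasoglu. JSJ-decompositions of finitely presented groups and complexes of groups. \emph{Geom. Funct. Anal.} 16 (2006).
\bibitem[GJLL98]{GJLL} D. Gaboriau, A. Jaeger, G. Levitt and M. Lustig. An index for counting fixed points of automorphisms of free groups. \emph{Duke Math. J.} 93 (1998).
\bibitem[GaL95]{GL95} D. Gaboriau and G. Levitt. The rank of actions on $\mathbb R$-trees. \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995).
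\bibitem[GS78]{GS} J. von zur Gathen and M. Sieveking. A bound on solutions of linear integer equalities and inequalities. \emph{Proc. Amer. Math. Soc.} 72 (1978).
\bibitem[Gui05]{Gui} V. Guirardel. C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres. \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).
\bibitem[GL11]{GL11} V. Guirardel and G. Levitt. Trees of cylinders and canonical splittings. \emph{Geom. Topol.} 15 (2011).
\bibitem[GL14]{GL15} V. Guirardel and G. Levitt. McCool groups of toral relatively hyperbolic groups. arXiv:1408.0418.
\bibitem[Kap16]{Kap} I. Kapovich. Detecting fully irreducible automorphisms: a polynomial time algorithm. With an appendix by M. C. Bell. arXiv:1609.03820.
\bibitem[KLV01]{KLV} S. Krsti\'c, M. Lustig and K. Vogtmann. An equivariant Whitehead algorithm and conjugacy for roots of Dehn twist automorphisms. \emph{Proc. Edinb. Math. Soc.} 44 (2001).
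\bibitem[LSV13]{LSV} M. Ladra, P. V. Silva and E. Ventura. Bounding the gap between a free group (outer) automorphism and its inverse. arXiv:1212.6749.
\bibitem[Loh06]{Loh} M. Lohrey. Word problems and membership problems on compressed words. \emph{SIAM J. Comput.} 35 (2006).
\bibitem[Los96]{Los} J. E. Los. On the conjugacy problem for automorphisms of free groups. \emph{Topology} 35 (1996).
\bibitem[Lym21]{Lym} R. A. Lyman. Train track maps on graphs of groups. arXiv:2102.02848.
\bibitem[MM00]{MM} H. A. Masur and Y. N. Minsky. Geometry of the complex of curves II. \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem[Sch08]{Sch} S. Schleimer. Polynomial-time word problems. \emph{Comment. Math. Helv.} 83 (2008).
\bibitem[Sel95]{Sel} Z. Sela. The isomorphism problem for hyperbolic groups I. \emph{Ann. of Math.} 141 (1995).
\bibitem[SW18]{SW} G. S\'enizergues and A. Wei\ss. The isomorphism problem for finite extensions of free groups is in PSPACE. arXiv:1802.07085.
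\bibitem[Sol97]{Sol} B. Solomyak. Dynamics of self-similar tilings. \emph{Ergodic Theory Dynam. Systems} 17 (1997).
\bibitem[Tao13]{Tao} J. Tao. Linearly bounded conjugator property for mapping class groups. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[Tou15]{Tou} N. Touikan. On the one-endedness of graphs of groups. \emph{Pacific J. Math.} 278 (2015).
\end{thebibliography}}

\end{document}
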